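\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algorithmic}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\pen}{\mathrm{pen}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Enc}{\mathrm{Enc}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\polylog}{\mathrm{polylog}\,}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\runin}[1]{\smallskip\noindent\textbf{#1}}

\title{A Better Algorithm and Exponential Hardness for Approximate Pure Nash Equilibria in Shapley Value Weighted Congestion Games}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask how well pure Nash equilibria can be approximated in polynomial time in weighted congestion games with polynomial cost functions of degree at most $d$. For both Shapley and proportional cost sharing, Feldotto, Gairing, Kotsialou and Skopalik achieved the factor $(d/\ln 2)^d\cdot\poly(d)$. We give a deterministic algorithm with factor $((1+o(1))\,d/\ln d)^d$. We then prove that an exponential dependence on $d$ is unavoidable: there is a constant $c>0$ such that, for every fixed $d\ge1$, computing a $2^{cd}$-approximate pure Nash equilibrium is PLS-complete, even with unit weights. To our knowledge, this is the first hardness of approximation by a constant factor for unweighted games with non-negative coefficients, and it is new already for linear costs. The reduction uses probabilistically checkable proofs to carry a witness from players with small costs to players with large costs.
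\end{abstract}

\section{Introduction}

When independent users share resources, the states that can persist are those in which nobody gains by changing her choice. These are the pure Nash equilibria. Rosenthal~\cite{Ros} showed that they exist in every \emph{congestion game}, where each player selects a set of resources and the cost of a resource depends on its number of users.

If players have weights, one must decide how the users of a resource divide its cost. \emph{Proportional sharing} may leave the game without a pure equilibrium. Kollias and Roughgarden~\cite{KR} showed that sharing by the \emph{Shapley value} guarantees one. Finding an equilibrium is nevertheless PLS-complete, even for unit weights and linear costs~\cite{FPT,ARV}. One therefore looks for $\rho$-approximate equilibria, in which no player can reduce her cost by a factor of more than $\rho$.

For polynomial costs of degree at most $d$ with non-negative coefficients, Caragiannis et al.~\cite{CFGS11,CFGS15} showed that a factor depending only on $d$ can be reached efficiently. The asymptotically best factor that we know of for weighted games is $(d/\ln2)^d\cdot\poly(d)$, due to Feldotto et al.~\cite{FGKS}. For Shapley games, the known hardness results did not exclude a factor $\poly(d)$, or even $1+\eps$.

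\subsection{Our Contributions}

Let $\varphi_d$ be the positive root of $(x+1)^d=x^{d+1}$, so that $\varphi_d=(1+o(1))\,d/\ln d$. We give a deterministic polynomial-time algorithm that computes a $\varphi_d^{\,d}\cdot\poly(d)$-approximate pure Nash equilibrium under Shapley or proportional sharing (Theorem~\ref{thm:alg}). This improves the factor of~\cite{FGKS} by $(\log d)^{(1-o(1))d}$. The algorithm never evaluates a Shapley value, so it needs no sampling, and it also applies to network games. The gain is asymptotic in $d$; for small $d$, earlier algorithms have better constants.

It is natural to hope for a factor polynomial in $d$, since exact equilibria exist under Shapley sharing and $d$-approximate equilibria exist under proportional sharing~\cite{CF}. We show that this is impossible unless all of PLS is solvable in polynomial time. There is an absolute constant $c>0$ such that computing a $2^{cd}$-approximate equilibrium is PLS-complete for every fixed $d\ge1$ (Theorem~\ref{thm:hard}). Under the same assumption, the case $d=1$ rules out an approximation scheme for linear congestion games.

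The hardness holds for unit weights, where the two sharing methods coincide, and with at most two potential users per resource. In this class the factor $2^d$ is trivial to achieve: every player takes the strategy that is cheapest when she is alone. So the best achievable factor there is $2^{\Theta(d)}$. For general games we do not close the gap. The logarithm of the best factor lies between $\Omega(d)$ and $O(d\log d)$.

\subsection{Further Related Work}

Caragiannis et al.\ obtained the factor $d^{O(d)}$ for unweighted games~\cite{CFGS11} and $d^{2d+o(d)}$ for weighted games~\cite{CFGS15}. Our algorithm keeps their division into phases, as does~\cite{FGKS}. Giannakopoulos et al.~\cite{GNS} gave a deterministic algorithm with factor $d^{d+o(d)}$, which they describe as being of the same order as that of~\cite{FGKS}. Skopalik and Ravindran Vijayalakshmi~\cite{SR} improved the constants for unweighted games of small degree, reaching $1.61+\eps$ for $d=1$. We take from them the idea of using modified costs for one of the two kinds of moves. Our potential adds the players' stand-alone costs to the social cost, much like the convex relaxation of Azar and Epstein~\cite{AE}. The number $\varphi_d^{\,d+1}$ is the price of anarchy under proportional sharing~\cite{ADGMS}.

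Skopalik and V\"ocking~\cite{SV} proved PLS-hardness of every constant factor for general cost functions. Their construction uses jumps that polynomials of fixed degree with non-negative coefficients do not have. Christodoulou et al.~\cite{CGGPW} proved that deciding whether an $\tilde O(\sqrt d)$-approximate equilibrium exists under proportional sharing is NP-hard. That result relies on non-existence, so it does not apply to potential games.

Gates with geometrically decreasing weights, and locks, are standard in PLS reductions~\cite{SY,SV}. Our proof system is assembled from standard parts: arithmetization, low-degree testing, correction along curves, and composition~\cite{BFLS,AS,ALMSS,BS,BGHSV,Din}. A recent preprint~\cite{OAI} proves the PCP conjecture for the class PPAD; we do not use it.

\section{Our Model}\label{sec:model}

A weighted congestion game has a set $N$ of $n$ players and a set $E$ of resources. Player $i$ has a weight $w_i>0$ and a strategy set $\mathcal P_i\subseteq2^E$. In a state $P$, the load $f_e(P)$ is the total weight of the users of $e$, and $f_e^D(P)$ counts only the users in $D\subseteq N$. The state $(P_{-i},Q_i)$ arises when $i$ switches to $Q_i$, and $P_{-D}$ arises when the players in $D$ are deleted. Each cost function $c_e$ is a polynomial of degree at most $d$ with non-negative coefficients. The degree $d\ge1$ is fixed, and all numbers are rationals written in binary. The joint cost of $e$ is $f_e\,c_e(f_e)$, and the social cost $SC(P)$ is the sum of the joint costs.

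\runin{Shapley values.} The users of $e$ arrive in uniformly random order, and each pays the expected increase of the joint cost caused by her arrival. The total payment of player $i$ is $X_i(P)$.

\runin{Proportional sharing.} Player $i$ pays $Y_i(P)=\sum_{e\in P_i}w_i\,c_e(f_e(P))$. For unit weights, $X_i=Y_i$.

\runin{$\rho$-approximate pure Nash equilibrium.} A state $P$ is a $\rho$-PNE if $X_i(P)\le\rho\,X_i(P_{-i},Q_i)$ for all $i$ and all $Q_i\in\mathcal P_i$. Under proportional sharing, $Y_i$ replaces $X_i$.

\runin{Conventions for the algorithm.} Both sharing methods are linear in $c_e$. We may thus split resources into monomials and assume that the joint cost of $e$ is $a_ef_e^{\,p_e}$, with $a_e>0$ and $1\le p_e\le d+1$. A player who then has an empty strategy takes it and is removed. We only need that a shortest strategy in $\mathcal P_i$, for given non-negative resource lengths, can be found in polynomial time.

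\section{Algorithmic Approach and Outline}

The algorithm treats players in decreasing order of cost. Before a player is fixed for good, she first makes \emph{fine} moves, which are small improvements, and later \emph{coarse} moves, which are improvements by a large factor $s$. The fine moves must leave so little potential that coarse moves cannot start a chain reaction. How well they do so determines $s$.

Under Shapley sharing, a player who carries a large part of a load pays too little for the cost that she would cause to newcomers. We therefore make fine moves with respect to marginal costs plus a large surcharge on the stand-alone cost. Coarse moves use proportional costs. As a result, the size of the surcharge is added to the approximation factor and does not multiply it. Section~\ref{sec:prop} collects the properties of these costs, and Section~\ref{sec:comp} analyzes the algorithm.

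The lower bound in Section~\ref{sec:hard} builds the chain reaction that the algorithm prevents. A single player with very small cost has almost no effect on a player with large cost. Information must therefore travel upwards through many layers of increasing cost. Approximate stability allows errors in each layer, so we encode the information as a probabilistically checkable proof that can be repaired between layers.

\section{Modified Cost and Potential Properties}\label{sec:prop}

We first record a weak form of a comparison from~\cite{FGKS}.

\begin{lemma}\label{lem:compare}
In every state, $Y_i/(d+1)\le X_i\le(d+1)Y_i$.
\end{lemma}

Put $R=\lceil\varphi_d\rceil+3$, $A=R^{d+1}$ and $\lambda=(d+2)(R+1)^{d+1}$. The marginal cost, the modified cost and the potential are
\begin{align*}
m_i(P)&=\sum_{e\in P_i}a_e\bigl(f_e(P)^{p_e}-(f_e(P)-w_i)^{p_e}\bigr),\\
M_i(P)&=m_i(P)+A\sum_{e\in P_i}a_ew_i^{p_e},\qquad
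\Psi(P)=SC(P)+A\sum_{i}\sum_{e\in P_i}a_ew_i^{p_e}.
\end{align*}
For $D\subseteq N$ let $\Psi_D(P)=\Psi(P)-\Psi(P_{-D})$ and $C_D(P)=SC(P)-SC(P_{-D})$. For a vector $z\ge0$ of loads let $\Lambda(z)=\sum_ea_ez_e^{p_e}$.

\begin{proposition}\label{prop:basic}
The following hold in every state.
\begin{enumerate}
\item[(a)] $Y_i\le m_i\le(d+1)Y_i$ and $m_i\le M_i\le\lambda Y_i$.
\item[(b)] A move of player $i$ changes $\Psi$ and $M_i$ by the same amount.
\item[(c)] $\Lambda(f^D)\le C_D\le\Psi_D\le\sum_{i\in D}M_i$.
\item[(d)] If $P_i=P'_i$ and $|f_e(P)-f_e(P')|\le z_e$ for all $e$, then
$Y_i(P')\le3Y_i(P)+(d+1)^{d+1}\Lambda(z)$.
\end{enumerate}
\end{proposition}

The next inequality is the source of the improvement. Its first term on the right contains no surcharge.

\begin{lemma}\label{lem:smooth}
If $P$ and $Q$ agree outside $D$, then
\[
\sum_{i\in D}M_i(P_{-i},Q_i)\le\lambda\,C_D(Q)+\Bigl(1-\frac1R\Bigr)\sum_{i\in D}M_i(P).
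\]
\end{lemma}

\section{Computation of Approximate Pure Nash Equilibria}\label{sec:comp}

Algorithm~\ref{alg} uses the parameters
\[
t=1+\frac1R,\qquad s=8(d+1)R^2\lambda,\qquad g=8ns^3(2d+2)^{d+1},
\]
and thresholds $b_r=b_0g^{-r}$. In phase $r$, a switch of an unfinished player $i$ to $Q_i$ is
\begin{itemize}
\item a \emph{coarse move} if $M_i(P)\ge b_r$ and $Y_i(P)>s\,Y_i(P_{-i},Q_i)$;
\item a \emph{fine move} if $b_{r+1}\le M_i(P)<b_r$ and $M_i(P)>t\,M_i(P_{-i},Q_i)$.
\end{itemize}
Both kinds of moves are found by computing shortest strategies.

\begin{algorithm}
\caption{Approximate equilibria by coarse and fine moves}\label{alg}
\begin{algorithmic}
\STATE Choose any state $P$ and set $b_0=2\max_iM_i(P)$. All players are unfinished.
\FOR{$r=0,1,2,\dots$ as long as some player is unfinished}
\WHILE{an unfinished player has a coarse or a fine move}
\STATE Perform this move.
\ENDWHILE
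\STATE Declare every player with $M_i(P)\ge b_r$ finished.
\ENDFOR
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:alg}
For every fixed $d\ge1$, Algorithm~\ref{alg} runs in deterministic polynomial time. Its output is an $\alpha$-PNE under both Shapley and proportional sharing, where
\[
\alpha=\varphi_d^{\,d}\cdot\poly(d)=\Bigl((1+o(1))\frac{d}{\ln d}\Bigr)^d .
\]
\end{theorem}

\begin{proof}
The main step bounds the potential of the players who move in one phase.

\begin{lemma}\label{lem:phase}
Let $P$ be the state at the start of phase $r$, let $Q$ be any state reached in this phase, and let $D$ be the set of players who moved in between. Then $\Psi_D(Q)\le\Psi_D(P)\le snb_r$.
\end{lemma}

This limits both the length of a phase and its effect on finished players.

\begin{lemma}\label{lem:time}
There are polynomially many phases, and each has at most $(R+1)sng=d^{O(d)}n^2$ moves.
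\end{lemma}

\begin{lemma}\label{lem:factor}
The final state is a $21s$-PNE under proportional sharing.
\end{lemma}

By Lemma~\ref{lem:compare}, the final state is a $21(d+1)^2s$-PNE under Shapley sharing. Write $\varphi=\varphi_d$, so that $(1+1/\varphi)^d=\varphi$. Taking logarithms gives $\varphi=(1+o(1))\,d/\ln d$. Moreover,
\[
(R+1)^d\le(\varphi+5)^d\le\varphi^d(1+1/\varphi)^{5d}=\varphi^{d+5}.
\]
Hence $s=\varphi^d\cdot\poly(d)$, which proves the theorem.
\end{proof}

\section{Hardness of Approximate Pure Nash Equilibria}\label{sec:hard}

We prove hardness for an intermediate class of games and then implement these as congestion games. The notation of Sections~\ref{sec:prop} and~\ref{sec:comp} is no longer in force. We write $\dist$ for relative Hamming distance. All constants hidden in $O(\cdot)$ and $\Omega(\cdot)$ are absolute.

\subsection{Penalty Games}\label{sec:pen}

In a \emph{penalty game}, each player has an explicit finite set of strategies. A \emph{feature} of a player is a function of her strategy with at most $q$ values, where $q$ is an absolute constant. A \emph{rule} has a positive weight. It either forbids some values of one feature, or forbids some pairs of values of two features of different players. Let $\pen_i(P)$ be the total weight of the violated rules that involve $i$, and let $W_i$ be the total weight of all rules that involve $i$. A state $P$ is \emph{$(\rho,\eta)$-stable} if
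\begin{equation}\label{eq:stable}
\pen_i(P)\le\rho\cdot\pen_i(P_{-i},Q_i)+\eta W_i\qquad\text{for all $i$ and $Q_i$.}
\end{equation}

\begin{lemma}\label{lem:impl}
A penalty game can be turned in polynomial time into an unweighted congestion game on the same states, with at most two potential users per resource, in either of two ways:
\begin{enumerate}
\item[(a)] with costs $ax^d$, such that $\pen_i\le X_i\le\pen_i+q2^{-d}W_i$;
\item[(b)] with costs $ax$, such that $X_i=\pen_i+qW_i$.
\end{enumerate}
\end{lemma}

Fix an integer $\rho\ge2$. Let $\kappa$ be a sufficiently large absolute integer and put
\[
\eps_0=(\kappa\rho)^{-2},\qquad\eps_1=\eps_0^{10},\qquad\eta=\eps_1^{14}=(\kappa\rho)^{-280}.
\]
From now on ``stable'' means $(\rho,\eta)$-stable, and $\eps$ stands for $\eps_0$ or $\eps_1$. In both cases $\rho\eps\le1/\kappa$ and $\eta\le\eps^{14}$.

A \emph{gadget} is a set of new players and rules. Its rules may read features of other players. The \emph{load} on a new player is the total weight of the rules outside the gadget that involve her. The guarantee of a gadget holds in every stable state of every penalty game that contains it and respects the stated limits on loads. Multiplying all weights and limits by $\omega$ gives the gadget \emph{at scale $\omega$}.

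\begin{lemma}\label{lem:circuit}
For a Boolean circuit with $\sigma$ gates of fan-in two, whose inputs are Boolean features, there is a gadget of total weight at most $1$ with the following guarantee. If the loads sum to at most $\eps^{\sigma+1}$, then designated features of the gadget equal the outputs of the circuit.
\end{lemma}

This gadget can only pass information to much lighter players. The remaining constructions reverse that direction.

\subsection{Self-Correcting Proofs}\label{sec:pcp}

Fix an absolute constant $\Delta>0$ and a family $\Enc$ of binary codes of polynomial length that can be encoded, and decoded from a $4\Delta$ fraction of errors, in polynomial time~\cite{For}. We call a code $\Gamma\subseteq\{0,1\}^\ell$ \emph{good} if it comes with a circuit that maps every string within distance $\Delta$ of a codeword to that codeword. Distinct codewords then have distance more than $\Delta$. A \emph{task} is a good code $\Gamma$ together with a membership circuit for a subset $\Gamma_1\subseteq\Gamma$. Its size is $\ell$ plus the sizes of the two circuits.

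We need a proof system in which every symbol of a correct proof can be recovered from a noisy copy by solving small tasks.

\begin{lemma}\label{lem:pcp}
There is a fixed alphabet $\Sigma\supseteq\{0,1\}$ with the following property. From a circuit $V(u,w)$ of size $\sigma$ with $|u|=\ell$, one can construct in time $\poly(\sigma)$:
\begin{itemize}
\item a set $U$ of variables over $\Sigma$, which contains disjoint sets $T$ and $y=(y_1,\dots,y_\ell)$ of Boolean variables;
\item a distribution $\nu$ on constraints, each on at most two variables;
\item for each $v\in U$, a list of \emph{probes}, which are tuples of variables from $T$;
\item for each $v$, each probe $\tau$ of $v$ and each value $x$ of $v$, a task of size $\polylog\sigma$.
\end{itemize}
There is a set of \emph{honest} assignments $h$ to $U$ such that:
\begin{enumerate}
\item[(a)] Honest assignments satisfy all constraints. From $(u,w)$ with $V(u,w)=1$, an honest $h$ with $h(y)=u$ can be computed in polynomial time.
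\item[(b)] If an assignment $a$ violates constraints of measure at most $\delta$, and $\delta$ is below an absolute constant, then some honest $h$ has $\dist(a(T),h(T))=O(\delta)$ and $\dist(a(y),h(y))=O(\delta)$.
\item[(c)] Each $y_j$ occurs in constraints of measure at most $1/\ell$. For each $v$, a random entry of a random probe of $v$ is uniform in $T$.
\item[(d)] For honest $h$, the task of $(v,\tau,x)$ has $h(\tau)\in\Gamma$, and $h(\tau)\in\Gamma_1$ if and only if $h(v)=x$.
\item[(e)] From any string within distance $\Delta/3$ of $h(T)$, where $h$ is honest, a $w$ with $V(h(y),w)=1$ can be computed in polynomial time.
\end{enumerate}
\end{lemma}

\subsection{Detectors and Latches}\label{sec:latch}

A \emph{detector of quality $\eps$} for a task $(\Gamma,\Gamma_1)$ is a gadget that reads Boolean features $u=(u_1,\dots,u_\ell)$ and has one Boolean output feature. The rules reading $u_j$ have total weight at most $1/\ell$. Only the output player may carry load, and at most $\eps$. The guarantee is that, whenever $\dist(u,u^*)\le\eps$ for some $u^*\in\Gamma$, the output is $1$ exactly if $u^*\in\Gamma_1$.

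Unlike a circuit, a detector loses only a constant factor in weight between its input and its output. For tiny tasks a single player suffices.

\begin{lemma}\label{lem:base}
A detector of quality $\eps_0$ for a task of size $\sigma$ can be built in time $2^{O(\sigma)}$.
\end{lemma}

Our central gadget is the \emph{latch}. Let $V(u,w)$ be a circuit that accepts only strings $u$ from a good code $\Gamma$. Apply Lemma~\ref{lem:pcp} to $V$, and suppose that we have detectors of quality $\eps$ for the resulting tasks. The latch reads Boolean \emph{input} features $u_1,\dots,u_\ell$, and a Boolean \emph{source} feature $z_{v,x}$ for every $v\in U$ and every value $x$ of $v$. The sources \emph{present} $h$ if $z_{v,x}=1$ exactly when $h(v)=x$.

Let $\mu$ be the average of three distributions on $U$: a random variable of a $\nu$-random constraint, the uniform distribution on $T$, and the uniform distribution on $y$. We discard variables with $\mu(v)=0$.

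The latch has layers $k=1,\dots,K$. Each layer has a \emph{flag} player with strategies on and off. It has a \emph{register} player $r_v$ for each $v\in U$, whose strategies are the values of $v$ and a blank $\bot$. It also has a \emph{relay} player $r'_v$ with strategies $0,1,\bot$ for each $v\in T$. The \emph{readout} of a layer is the string of its relay values, with $\bot$ read as $0$. For each pair $(v,x)$, the layer receives $n_v$ Boolean \emph{signals}. Its rules are the following, with all weights multiplied by $S_k=2^{k-K-2}$.

\begin{center}
\begin{tabular}{lll}
 & forbidden event & weight\\\hline
R1 & the registers of constraint $\gamma$ are non-blank and violate $\gamma$ & $\nu(\gamma)$\\
R2 & $r_{y_j}=1-u_j$ & $1/\ell$\\
R3 & the flag is on and $r_v=\bot$ & $\eps^4\mu(v)$\\
R4 & the flag is off & $\eps^8$\\
R5 & the flag is off and $r'_v\ne\bot$ & $\eps^8/|T|$\\
R6 & $r'_v=\bot$ & $\eps^9/|T|$\\
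R7 & $\{r_v,r'_v\}=\{0,1\}$ & $\eps^9/|T|$\\
R8 & $r_v=x$ and a given signal for $(v,x)$ is $0$ & $\eps^{12}\mu(v)/n_v$\\
R9 & $r_v=\bot$ & $\eps^{13}\mu(v)$
\end{tabular}
\end{center}

In layer $1$ we have $n_v=1$, and the signal for $(v,x)$ is $z_{v,x}$. In layer $k+1$, $n_v$ is the number of probes of $v$. Each probe $\tau$ contributes one signal for $(v,x)$, namely the output of a detector for the task of $(v,\tau,x)$. This detector reads the readout of layer $k$ along $\tau$ and has scale $\eps^{10}S_k\mu(v)/n_v$. The flag and the readout of the latch are those of layer $K$.

The idea is as follows. While its flag is off, a layer copies the weak signals from below. Once the copy is a correct proof, the flag turns on, and the much heavier relays pass the proof to the next layer.

\begin{lemma}\label{lem:latch}
The rules of the latch that read $u_j$ weigh at most $1/(2\ell)$ in total, and those that read sources weigh at most $2^{-K}$ in total. Suppose that the load is at most $\eps^{10}$ on the flag, at most $\eps^{11}/|T|$ on each relay of layer $K$, and zero elsewhere. In a stable state with $\dist(u,u^*)\le\eps^5$ for some $u^*\in\Gamma$:
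\begin{enumerate}
\item[(a)] if the flag is on, then the readout is within distance $\Delta/3$ of $h(T)$ for some honest $h$ with $h(y)=u^*$;
\item[(b)] if the sources present an honest $h$ with $h(y)=u^*$, then the flag is on.
\end{enumerate}
\end{lemma}

The permitted loads do not depend on $K$, so the sources can be exponentially lighter than the flag. A latch fed by a circuit is itself a detector, which gives the next lemma.

\begin{lemma}\label{lem:compose}
A detector of quality $\eps_1$ for a task of size $\sigma$ can be built in time $2^{\polylog\sigma}$.
\end{lemma}

The tasks for a circuit $V$ of size $\sigma$ have size $\polylog\sigma$. Each of their detectors can thus be built in time $2^{\poly(\log\log\sigma)}$. Consequently, \emph{for $\eps=\eps_1$ a latch can be built in time $\poly(\sigma,K)$}.

\subsection{The Reduction}

\begin{theorem}\label{thm:hard}
There is a constant $c>0$ such that, for every fixed $d\ge1$, computing a $2^{cd}$-PNE is PLS-complete for unweighted congestion games with polynomial costs of degree at most $d$ and non-negative coefficients. This holds even if every resource has at most two potential users. The hardness therefore applies to weighted games under both Shapley and proportional sharing.
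\end{theorem}

\begin{proof}
Membership follows from Rosenthal's potential. We first show that finding a stable state of a penalty game is PLS-hard for every fixed integer $\rho\ge2$. We reduce from the PLS-complete problem \textsc{Flip}~\cite{JPY}. Given a circuit $\val$ with $m$ output bits, it asks for an input $w$ such that no single bit flip makes $\val(w)$ lexicographically larger.

\runin{Construction.} Let $\eps=\eps_1$. For $j=1,\dots,m$, let $V_j(u,w)=1$ if and only if $\beta=\val(w)$ satisfies
\[
\beta_j=1\quad\text{and}\quad u=\Enc(\beta_1\cdots\beta_{j-1}0\cdots0).
\]
Build a latch $L_j$ for $V_j$, and let $b_j=1$ if its flag is on and $b_j=0$ otherwise. The input of $L_j$ is the output of a circuit gadget $I_j$ that computes $\Enc(b_1\cdots b_{j-1}0\cdots0)$.

One more circuit gadget $J$ reads all flags and readouts and supplies all sources. If $b=0\cdots0$, it sets $w=0\cdots0$. Otherwise it takes the largest $j$ with $b_j=1$ and extracts $w$ from the readout of $L_j$ by Lemma~\ref{lem:pcp}(e). It then looks for a neighbor $w'$ of $w$ with $\val(w')>\val(w)$. If it finds one, it presents an honest assignment for $(\Enc(b_1\cdots b_{j-1}0\cdots0),w')$ to every $L_j$ for which $V_j$ accepts this pair. All other sources are $0$.

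Choose the scales in the order $I_1,L_1,\dots,I_m,L_m,J$. Each is taken so small that its gadget uses at most a $1/(2m)$ share of every load limit of the earlier gadgets. The size of $J$ does not depend on the number $K$ of layers. So we can finally choose $K$ so large that the rules reading sources respect the load limit of $J$. The number $K$ and the bit lengths of all weights are polynomial.

\runin{Correctness.} In a stable state, all circuit gadgets are correct by Lemma~\ref{lem:circuit}. We claim that $\val(w)\ge b$. This is clear if $b=0\cdots0$. Otherwise let $j$ be the largest index with $b_j=1$. By Lemmas~\ref{lem:latch}(a) and~\ref{lem:pcp}(e), $\val(w)$ begins with $b_1\cdots b_j$. The remaining bits of $b$ are zero, so the claim holds.

Suppose that $J$ finds a better neighbor $w'$. Then $\val(w')>b$. At the first position $j$ where these strings differ, $b_j=0$ and $V_j$ accepts $(\Enc(b_1\cdots b_{j-1}0\cdots0),w')$. So $J$ presents an honest assignment to $L_j$, and Lemma~\ref{lem:latch}(b) gives $b_j=1$, a contradiction. Hence $w$ solves \textsc{Flip}, and it can be computed from the state in polynomial time.

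\runin{Congestion games.} Let $\rho=\lfloor2^{d/300}\rfloor$. There is an absolute $d_0$ such that, for $d\ge d_0$, we have $\rho\ge2$ and $\rho q2^{-d}\le(\kappa\rho)^{-280}$. Every $\rho$-PNE of the game in Lemma~\ref{lem:impl}(a) is then stable.

For $d<d_0$, take $\rho=2$ and $\xi=(2\kappa)^{-280}/q$. A $(1+\xi)$-PNE $P$ of the linear game in Lemma~\ref{lem:impl}(b) satisfies
\[
\pen_i(P)\le(1+\xi)\,\pen_i(P_{-i},Q_i)+\xi qW_i,
\]
so it is stable. A sufficiently small $c>0$ covers both ranges of $d$.
\end{proof}

\appendix
\section*{Appendix}

\section{Proofs for the Properties in Section~\ref{sec:prop}}

All statements are sums over resources. We fix one resource, take $a_e=1$, and write $p=p_e$. We repeatedly use
\begin{equation}\label{eq:elem}
w(B+w)^{p-1}\le(B+w)^p-B^p\le p\,w(B+w)^{p-1}\qquad(B,w\ge0).
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:compare}]
Let $f$ be the load and let $B$ be the weight that arrives before $i$. The upper bound follows from~\eqref{eq:elem} and $B+w_i\le f$. For the lower bound, generate the order by independent uniform arrival times in $[0,1]$. Given that $i$ arrives at time $\theta$, the expectation of $B+w_i$ is at least $\theta f$. By~\eqref{eq:elem} and Jensen's inequality, her share is at least $w_i\int_0^1(\theta f)^{p-1}d\theta=w_if^{p-1}/p$.
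\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:basic}]
Part (a) follows from~\eqref{eq:elem}, from $w_i\le f_e$, and from $d+1+A\le\lambda$. Part (b) holds because $M_i(P)=\Psi(P)-\Psi(P_{-\{i\}})$.

In (c), the first inequality follows from~\eqref{eq:elem} and the second is immediate. For the third, delete the players of $D$ one at a time. By convexity, deleting $i$ lowers $\Psi$ by at most $M_i(P)$.

For (d), let $f=f_e(P)\ge w_i$ and $z=z_e$. If $z\le f/d$, then $w_i(f+z)^{p-1}\le3w_if^{p-1}$. Otherwise $w_i\le f<dz$, and $w_i(f+z)^{p-1}\le(d+1)^{d+1}z^p$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:smooth}]
Let $f=f_e(P)$, let $B$ be the load from outside $D$, and let $y=f_e^D(Q)$. The resource contributes $c=(B+y)^p-B^p$ to $C_D(Q)$, and $c\ge y(B+y)^{p-1}\ge y^p$. By convexity, it contributes at most $(f+y)^p-f^p+Ay^p$ to the left-hand side.

If $f\le R(B+y)$, then by~\eqref{eq:elem} this is at most $\bigl((d+1)(R+1)^d+A\bigr)c\le\lambda c$.

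Otherwise normalize $f=1$. Then $y<1/R$, and the users from $D$ in $P$ have total weight more than $1-1/R$. Put $\theta=(1+1/R)^p$. Since $R\ge\varphi_d$,
\[
\theta\le(1+1/\varphi_d)^{d+1}=\varphi_d+1\le R-2 .
\]
A user of weight $w$ has modified cost $1-(1-w)^p+Aw^p$ on this resource. We claim that this is at least $wR(1-1/\theta)$. If $w\le1/R$, concavity gives
\[
1-(1-w)^p\ge wR\bigl(1-(1-1/R)^p\bigr)\ge wR(1-1/\theta).
\]
If $w>1/R$, then $Aw^p\ge wR$. So the resource contributes to $\sum_{i\in D}M_i(P)$ an amount
\[
\pi\ge(R-1)\frac{\theta-1}{\theta}\ge\frac{R-1}{R-2}(\theta-1).
\]
Hence $(1+y)^p-1\le\theta-1\le(1-1/R)\pi$. Together with $Ay^p\le\lambda c$, this proves the claim.
\end{proof}

\section{Proofs for the Computation in Section~\ref{sec:comp}}

\begin{proof}[Proof of Lemma~\ref{lem:phase}]
Consider a coarse move of $i$, and mark values after the move by a prime. We have $M_i\ge Y_i>sY'_i$ and $M'_i\le\lambda Y'_i\le sY'_i/2$. So $\Psi$ drops by
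\begin{equation}\label{eq:drop}
M_i-M'_i\ge\max\Bigl\{\frac{M_i}2,\ \frac{s}{2(d+1)}\,m'_i\Bigr\}.
\end{equation}
Fine moves also decrease $\Psi$. As $P_{-D}=Q_{-D}$, we get $\Psi_D(Q)\le\Psi_D(P)$. Put $Z=\sum_{i\in D}M_i(P)$. By Proposition~\ref{prop:basic}(c), $\Psi_D(P)\le Z$, so the total drop from $P$ to $Q$ is at most $Z$.

Insert the players of $D$ into $Q_{-D}$ in the order of their last moves. When $i$ made her last move, all players inserted before her were already on their strategies in $Q$. By convexity, inserting $i$ raises $SC$ by at most her marginal cost $m'_i$ just after that move. If the move was fine, then $m'_i<b_r$. If it was coarse, \eqref{eq:drop} applies. Therefore
\[
C_D(Q)\le nb_r+\frac{2(d+1)}sZ .
\]

At the start of phase $r$, an unfinished player with $M_i(P)\ge b_r$ has no fine move of phase $r-1$, and $M_i(P)<b_{r-1}$. For $r=0$ there is no such player. Hence $M_i(P)\le b_r+tM_i(P_{-i},Q_i)$ for all $i\in D$. Summing and applying Lemma~\ref{lem:smooth} gives
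\[
Z\le nb_r+2\lambda C_D(Q)+(1-R^{-2})Z .
\]
Substituting the bound on $C_D(Q)$ and the value of $s$ yields $Z\le3R^2\lambda nb_r+Z/2$. Thus $Z\le snb_r$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:time}]
By~\eqref{eq:drop} and the definition of a fine move, each move in phase $r$ lowers $\Psi$ by at least $b_{r+1}/(R+1)$. By Lemma~\ref{lem:phase}, the total drop in the phase is at most $snb_r$. This bounds the number of moves. All players are finished after the first phase with $b_r\le\min_{i,e}a_ew_i^{p_e}$, and the index of that phase is polynomial in the input length.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:factor}]
Let $P^r$ be the state after phase $r$ and let $P^*$ be the final state. Suppose that $i$ is declared finished in phase $r$. Then $Y_i(P^r)\ge b_r/\lambda\ge b_r/s$, and $i$ has no coarse move. So for every $Q_i$,
\begin{equation}\label{eq:frozen}
Y_i(P^r_{-i},Q_i)\ge Y_i(P^r)/s\ge b_r/s^2 .
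\end{equation}
Let $z^j_e=|f_e(P^{r+j})-f_e(P^{r+j-1})|$ and $z=\sum_{j\ge1}z^j$. If $D$ is the set of movers in phase $r+j$, then $z^j_e$ is at most the larger of $f_e^D(P^{r+j})$ and $f_e^D(P^{r+j-1})$. Proposition~\ref{prop:basic}(c) and Lemma~\ref{lem:phase} give $\Lambda(z^j)\le2snb_{r+j}$. By convexity,
\[
\Lambda(z)\le\sum_{j\ge1}2^{-j}\Lambda(2^jz^j)\le\sum_{j\ge1}2^{jd}\cdot2snb_rg^{-j}\le\frac{2^{d+2}snb_r}g .
\]
Thus $(d+1)^{d+1}\Lambda(z)\le b_r/(2s^2)$. Player $i$ does not move after phase $r$, so the loads of $(P^r_{-i},Q_i)$ and $(P^*_{-i},Q_i)$ differ by at most $z$. Proposition~\ref{prop:basic}(d) and~\eqref{eq:frozen} now give
\[
Y_i(P^*)\le\tfrac72Y_i(P^r)\qquad\text{and}\qquad Y_i(P^r_{-i},Q_i)\le6Y_i(P^*_{-i},Q_i).
\]
With~\eqref{eq:frozen}, we obtain $Y_i(P^*)\le21s\,Y_i(P^*_{-i},Q_i)$.
\end{proof}

\section{Proofs for the Penalty Games in Section~\ref{sec:pen}}

\begin{proof}[Proof of Lemma~\ref{lem:impl}]
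Consider a two-player rule of weight $\omega$. For each forbidden pair of values, create a resource. Each of the two players includes it in those strategies that have her value of the pair. A strategy contains at most $q$ resources of the rule. Exactly one of them has two users if the rule is violated, and none has otherwise. For a one-player rule of weight $\omega$, add a private resource with cost $\omega x^d$ in (a), or $\omega x$ in (b), to the violating strategies.

For (a), give the resources of a two-player rule the cost $\omega(x/2)^d$. For (b), give them the cost $\omega x$. In that case $X_i-\pen_i$ depends only on the strategy of $i$ and lies in $[0,qW_i]$. Finally, give each strategy a private resource of its own. In (a) it has cost zero, and in (b) it raises $X_i-\pen_i$ to $qW_i$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:circuit}]
Number the gates in topological order. Gate $j$ is a player with strategies $\{0,1\}^2$, and her output feature is the gate function of her strategy. Two rules of weight $\eps^j$ require her two bits to equal the two features that feed the gate. Constants are features of a player with one strategy. The total weight is at most $1$.

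All other rules involving gate $j$ weigh at most $4\eps^{j+1}$ together, and she can always satisfy her own two rules. If she violated one of them, \eqref{eq:stable} would give $\eps^j\le4\rho\eps^{j+1}+3\eta\eps^j$, which is false.
\end{proof}

\section{Proof for the Proof System in Section~\ref{sec:pcp}}

We use two published results.

\runin{Low-degree test~\cite{ALMSS}.} There are constants $c_0$ and $\delta_0>0$ with the following property. Let $\F$ be a prime field with $|\F|\ge c_0D^3$ and let $f:\F^k\to\F$. Suppose that, for random $\mathbf x,\mathbf z\in\F^k$, the function $t\mapsto f(\mathbf x+t\mathbf z)$ has expected distance at most $\delta\le\delta_0$ from the polynomials of degree at most $D$. Then $f$ is within distance $2\delta$ of a polynomial of total degree at most $D$.

For small $\delta$ this extends to vector-valued $f$, with distance $4\delta$. Indeed, each linear combination $\langle\lambda,f\rangle$ is within $2\delta$ of a polynomial $F_\lambda$. The polynomials $F_{\lambda+\lambda'}$ and $F_\lambda+F_{\lambda'}$ are within $6\delta$ of each other, so they are equal by the Schwartz--Zippel lemma. Hence $F_\lambda=\langle\lambda,F\rangle$ for one tuple $F$ of polynomials. Averaging over $\lambda$ gives $(1-1/|\F|)\,\dist(f,F)\le2\delta$.

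\runin{Assignment testers~\cite{BGHSV,Din}.} A circuit on Boolean variables can be transformed in polynomial time into a list of two-variable constraints. They involve its input variables and new variables over a fixed alphabet $\Sigma$. For an accepted input, a setting of the new variables that satisfies all constraints can be computed in polynomial time; we call it \emph{canonical}. For an input at distance $\delta$ from the accepted inputs, every setting violates an $\Omega(\delta)$ fraction of the constraints.

\begin{proof}[Proof of Lemma~\ref{lem:pcp}]
\runin{Arithmetization.} Assume that $V$ consists of NAND gates and has at most $\sigma$ wires, where $\sigma$ exceeds a suitable constant. Let $H=\{0,\dots,\lceil\log_2\sigma\rceil-1\}$, $m=\lceil\log\sigma/\log|H|\rceil$ and $D=6m|H|$. Take a prime field with $|\F|=\Theta(D^3)$ and a sufficiently large constant of proportionality. Then $|\F|=\polylog\sigma$ and $|\F|^{3m}=\poly(\sigma)$.

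Index the wires by elements of $H^m$. A function $\alpha:H^m\to\F$ describes an accepting computation exactly if it satisfies
\begin{align*}
\alpha(i)\alpha(i)-\alpha(i)&=0&&\text{for each input wire $i$},\\
\alpha(i)\alpha(j)+\alpha(k)-1&=0&&\text{for each gate $k=\mathrm{NAND}(i,j)$},\\
\alpha(o)-1&=0&&\text{for the output gate $o$}.
\end{align*}
Attach these equations to the triples $(i,i,i)$, $(i,j,k)$ and $(o,o,o)$, and attach $0=0$ to all other triples. The equation at $\mathbf x=(x_1,x_2,x_3)\in H^{3m}$ then reads
\[
\phi_1(\mathbf x)\alpha(x_1)\alpha(x_2)+\phi_2(\mathbf x)\alpha(x_3)+\phi_3(\mathbf x)=0.
\]
Extend $\phi_1,\phi_2,\phi_3$ to polynomials of individual degree less than $|H|$. Let $Z_j(\mathbf x)$ be the product, over $a\in H$, of the $j$-th coordinate of $\mathbf x$ minus $a$.

A tuple $F=(F_0,\dots,F_{3m})$ of polynomials on $\F^{3m}$ of total degree at most $D$ is \emph{valid} if, for all $\mathbf x=(x_1,x_2,x_3)$ and $\mathbf x'=(x_1,x_2',x_3')$,
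\begin{equation}\label{eq:valid}
\begin{gathered}
F_0(\mathbf x)=F_0(\mathbf x'),\\
\phi_1(\mathbf x)F_0(\mathbf x)F_0(x_2,x_3,x_1)+\phi_2(\mathbf x)F_0(x_3,x_1,x_2)+\phi_3(\mathbf x)=\sum_{j=1}^{3m}F_j(\mathbf x)Z_j(\mathbf x).
\end{gathered}
\end{equation}
For valid $F$, the function $\alpha(x)=F_0(x,0,0)$ on $H^m$ is an accepting computation. Conversely, given an accepting computation, let $F_0$ be its extension in $x_1$ of individual degree less than $|H|$. The left side of the second equation then has degree at most $D$ and vanishes on $H^{3m}$. Dividing it by $Z_1,\dots,Z_{3m}$ yields $F_1,\dots,F_{3m}$ in polynomial time. Let $\xi_j=(i,0,0)$, where $i$ is the wire of $u_j$.

\runin{Constraints.} The set $T$ has one block of bits for each point $\mathbf x\in\F^{3m}$, meant to hold $\Enc(F(\mathbf x))$. We use three kinds of tests.
\begin{enumerate}
\item[(L)] For random $\mathbf x,\mathbf z$, read the blocks at $\mathbf x+t\mathbf z$ for all $t\in\F$. They must encode the values of a tuple of univariate polynomials of degree at most $D$.
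\item[(A)] For random $\mathbf x,\mathbf x'$ as above, read the blocks at the four points in~\eqref{eq:valid}. They must encode values that satisfy~\eqref{eq:valid}.
\item[(I)] For random $j$ and $\mathbf z$, read the blocks at $\xi_j+t\mathbf z$ for all $t\ne0$. Then read $y_j$ repeatedly, so that it makes up half of the string read. The blocks must encode a tuple $G(t)$ of degree at most $D$, and each copy of $y_j$ must be $1$ if $G_0(0)=1$ and $0$ otherwise.
\end{enumerate}
Each test is a circuit of size $\polylog\sigma$. Apply the assignment tester to it with fresh new variables, and then identify the positions that read the same variable. The set $U$ consists of $T$, $y$ and all new variables. The distribution $\nu$ picks a kind uniformly, then a test of this kind, and then one of its constraints.

Each valid $F$ defines an honest assignment $h$. It puts $\Enc(F(\mathbf x))$ in the blocks, sets $y_j=F_0(\xi_j)$, and uses the canonical settings elsewhere. This proves (a) and the first part of (c).

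\runin{Soundness.} Let $a$ be as in (b). For each kind of test, the string read has expected distance $O(\delta)$ from the accepted strings. Let $f(\mathbf x)$ be the result of decoding the block at $\mathbf x$, and any value if decoding fails. A block within distance $4\Delta$ of the encoding of a value decodes to that value.

By (L), $f$ has expected distance $O(\delta)$ from degree-$D$ tuples on a random line. So $\dist(f,F)=O(\delta)$ for a tuple $F$ of degree at most $D$. Comparing each block with the nearest accepted string on a random line through it shows that $a(T)$ is within $O(\delta)$ of the encoding of $F$.

By (A) and Markov's inequality, $f$ satisfies~\eqref{eq:valid} with probability $1-O(\delta)$. Each of the four points is uniform, so the same holds for $F$. The equations have degree at most $3D$. By the Schwartz--Zippel lemma they hold identically, and $F$ is valid. Let $h$ be its honest assignment.

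Fix $j$ with $a(y_j)\ne h(y_j)$ and consider test (I) with random $\mathbf z$. The points $\xi_j+t\mathbf z$ are uniform for $t\ne0$, so the first half of the string read has expected distance $O(\delta)$ from its value under $h$. An accepted string whose tuple $G$ is the restriction of $F$ differs from the string read in the entire second half. Any other accepted string has a first half at distance $\Omega(1)$ from the value under $h$. So the expected distance from the accepted strings is $\Omega(1)$. This can hold only for an $O(\delta)$ fraction of the indices $j$, which proves (b).

\runin{Probes.} Put $k=D+4$. For each $v\in U$ there are points $\mathbf p_1,\dots,\mathbf p_k$ such that $h(v)$ is computed from $F(\mathbf p_1),\dots,F(\mathbf p_k)$ by a circuit of size $\polylog\sigma$. One point suffices for the variables in $T$ and $y$. Four points suffice for the new variables of a test (A), and $D+1$ points of the line suffice for those of a test (L) or (I).

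For $\mathbf z\in\F^{3m}$, let $\gamma_{\mathbf z}$ be the curve of degree at most $k$ with $\gamma_{\mathbf z}(0)=\mathbf z$ and $\gamma_{\mathbf z}(i)=\mathbf p_i$ for $i=1,\dots,k$. The corresponding probe of $v$ lists the blocks at $\gamma_{\mathbf z}(t)$ for all $t\in\F\setminus\{1,\dots,k\}$. For each such $t$, the Lagrange coefficient of $\mathbf z$ is nonzero. So $\gamma_{\mathbf z}(t)$ is uniform, which completes (c).

Let $\Gamma$ consist of the blockwise encodings of tuples of univariate polynomials of degree at most $kD$, evaluated at these $t$. Note that $kD\le(|\F|-k)/4$. With at most a $\Delta$ fraction of errors, at most a quarter of the blocks decode wrongly, and Reed--Solomon decoding recovers the tuple. So $\Gamma$ is good. For honest $h$, the probe holds the codeword of $F\circ\gamma_{\mathbf z}$. Evaluating this tuple at $1,\dots,k$ gives the values $F(\mathbf p_i)$, and hence $h(v)$. Let $\Gamma_1$ be the set of codewords for which this computation returns $x$. This proves (d).

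For (e), part (c) and Markov's inequality show that, for every $v\in T$, at least two thirds of the probes read a string within $\Delta$ of $h(\tau)$. Decoding and taking majorities recovers $h(T)$. This gives $F_0$, and thus $w$.
\end{proof}

\section{Proofs for the Detectors and Latches in Section~\ref{sec:latch}}

\begin{proof}[Proof of Lemma~\ref{lem:base}]
Use one player whose strategies are the words of $\Gamma_1$ and a strategy off. Her output is $0$ exactly when she is off. Being off violates a rule of weight $1/(\kappa\rho)$. For each $j$, holding a word whose $j$-th bit differs from $u_j$ violates a rule of weight $1/\ell$. Including the load, her rules weigh at most $3$.

If $u^*\in\Gamma_1$ and she is off, the deviation to $u^*$ gives $1/(\kappa\rho)\le2\rho\eps_0+3\eta$. If $u^*\notin\Gamma_1$ and she holds a word, the deviation to off gives $\Delta-\eps_0\le1/\kappa+\rho\eps_0+3\eta$. Both inequalities are false for large $\kappa$.
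\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:latch}]
The bounds on the rules reading inputs and sources follow from $\sum_kS_k\le1/2$ and $S_1=2^{-K-1}$. The only load on a detector is one rule R8, whose weight is $2\eps^2$ times the scale of the detector. So all detectors meet their guarantee.

Fix a layer and divide all weights by its scale. The definition of $\mu$ and Lemma~\ref{lem:pcp}(c) give
\[
\sum_{\gamma\ni v}\nu(\gamma)\le6\mu(v),\qquad
\frac1{|T|}\le3\mu(v)\ \ (v\in T),\qquad
\frac1{3\ell}\le\mu(y_j)\le\frac1\ell .
\]
Hence the rules of the register $r_v$ weigh $O(\mu(v))$ in total. Apart from R5--R7, the rules involving a relay weigh $O(\eps^{10})/|T|$. This follows from Lemma~\ref{lem:pcp}(c) for $k<K$, and from the load limit for $k=K$. Apart from R3--R5, the rules involving the flag weigh at most $4\eps^{10}$, and all its rules together weigh at most $1$. Let $\mu(\bot)$ denote the measure of the blank registers.

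\medskip\noindent\emph{Claim 1. If the flag of the layer is on, then its readout is within $O(\rho\eps^4)$ of $h(T)$ for an honest $h$ with $h(y)=u^*$.}

The flag has penalty at least $\eps^4\mu(\bot)$, and would have at most $3\eps^8$ after turning off. By~\eqref{eq:stable}, $\mu(\bot)=O(\rho\eps^4)$.

A register that switches to $\bot$ violates only R3 and R9. So each register $r_v$ has penalty $O(\rho\eps^4)\mu(v)$. Summing over $v$, the violated rules R1 and R2 weigh $O(\rho\eps^4)$.

Let $a$ be the assignment held by the registers, with $\bot$ replaced by $0$. It violates constraints of measure $O(\rho\eps^4)$, and $\dist(a(y),u)=O(\rho\eps^4)$. Lemma~\ref{lem:pcp}(b) gives an honest $h$ within $O(\rho\eps^4)$ of $a$ on both $T$ and $y$. The strings $h(y)$ and $u^*$ lie in $\Gamma$ and are at distance less than $\Delta$. So they are equal.

Since the flag is on, each relay can satisfy R5--R7 and reach penalty $O(\eps^{10})/|T|$. Violating R6 or R7 costs $\eps^9/|T|$, which~\eqref{eq:stable} excludes. Thus $r'_v=r_v$ whenever $r_v\ne\bot$. At most a $3\mu(\bot)$ fraction of the registers in $T$ are blank, and the claim follows.

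\medskip\noindent\emph{Claim 2. Let $h$ be honest with $h(y)=u^*$. Call a signal for $(v,x)$ correct if it is $1$ exactly when $h(v)=x$. If, for every $(v,x)$, all but a fraction $\zeta=O(\rho\eps^3)$ of the signals are correct, then the flag is on.}

Suppose that the flag is off. A non-blank relay has penalty at least $\eps^8/|T|$, and a blank one has at most $2\eps^9/|T|$. So all relays are blank. No register can then violate R3 or R7, whatever she plays.

A register holding a value other than $h(v)$ has penalty at least $(1-\zeta)\eps^{12}\mu(v)$ from R8. With $\bot$ she would have $\eps^{13}\mu(v)$. By~\eqref{eq:stable}, $r_v\in\{h(v),\bot\}$ for all $v$.

Suppose that $r_v=\bot$ and that $v$ is not a variable $y_j$ with $u_j\ne u^*_j$. Switching to $h(v)$ violates neither R1 nor R2, because $h$ satisfies all constraints. It leaves penalty at most $\zeta\eps^{12}\mu(v)$. Then~\eqref{eq:stable} gives $\eps^{13}\le O(\rho^2\eps^{15})+O(\eta)$, which is false.

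So only registers $y_j$ with $u_j\ne u_j^*$ can be blank, and $\mu(\bot)\le\eps^5$. The flag has penalty at least $\eps^8$, and would have at most $\eps^9+4\eps^{10}$ after turning on. This contradicts~\eqref{eq:stable} and proves the claim.

\medskip
Part (a) is Claim 1 for layer $K$. For (b), Claim 2 shows that the flag of layer $1$ is on. Suppose that the flag of layer $k<K$ is on, and let $h$ be given by Claim 1. By Lemma~\ref{lem:pcp}(c) and Markov's inequality, for each $v$ all but an $O(\rho\eps^3)$ fraction of the probes $\tau$ read a string within $\eps$ of $h(\tau)$. By Lemma~\ref{lem:pcp}(d), the detectors on these probes output signals that are correct for $h$. Claim 2 then shows that the flag of layer $k+1$ is on. Part (b) follows by induction.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:compose}]
Let $V$ be the membership circuit of $\Gamma_1$, with empty witness. Build its latch for $\eps=\eps_0$, using the detectors of Lemma~\ref{lem:base}. The sources are the outputs of a circuit gadget at scale $1/(2\ell)$. This circuit decodes $u$ and, if the result lies in $\Gamma_1$, presents an honest assignment for it. Choose $K=\poly(\sigma)$ so that $2^{-K}$ is below the load limit of this gadget. The output of the detector is the flag of the latch.

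The rules reading $u_j$ weigh at most $1/\ell$, and the flag tolerates load $\eps_0^{10}=\eps_1$. Let $\dist(u,u^*)\le\eps_1$ with $u^*\in\Gamma$. If $u^*\in\Gamma_1$, then the flag is on by Lemma~\ref{lem:latch}(b). If the flag is on, then Lemmas~\ref{lem:latch}(a) and~\ref{lem:pcp}(e) give $u^*\in\Gamma_1$. The construction has $\poly(\sigma)$ parts, and each is built in time $2^{\polylog\sigma}$.
\end{proof}

\end{document}
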